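\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{a4wide}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\Y}{\mathcal Y}
\newcommand{\OO}{\mathcal O}
\newcommand{\cost}{\mathcal C}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Flatness and null controllability of parabolic systems]{Flatness, null controllability and the Hautus test for parabolic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a converse to the flatness approach. A linear system governed by an analytic semigroup is null controllable with cost $\exp(CT^{-\gamma/(1-\gamma)})$ if and only if its Gevrey trajectories are parametrized by series in the time derivatives of an arbitrary function, with coefficients of size $C^i/i!^{1/\gamma}$. When there are finitely many controls, the parameter is a flat output with as many components. The heat equation in any smooth bounded domain, controlled from any open part of the domain or of its boundary, is shown to be flat. For systems of one-dimensional parabolic equations with integrable matrix coefficients and arbitrary controls, we show that flatness and null controllability are decided by a Hautus test on an explicit matrix, and we give an exact formula for the minimal null control time. No separation of the eigenvalues and no basis property of the eigenfunctions is assumed.
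\end{abstract}

\keywords{parabolic system; measurable coefficients; null controllability; minimal time; flatness; Gevrey functions; Hautus test}

\maketitle

\section{Introduction}
The heat equation was proved to be null controllable in one space dimension by the moment method \cite{FR}, and later in general domains by Carleman estimates \cite{FI,LR}. In dimension one, bounded measurable coefficients were treated in \cite{AE}. Martin, Rosier and Rouchon \cite{MRR} reached a large class of degenerate and singular coefficients by the flatness approach \cite{FLMR,LMR}. They write the state as
\be\label{series}
u(x,t)=\sum_{i\ge0}y^{(i)}(t)g_i(x),
\ee
where the \emph{flat output} $y$ is an arbitrary Gevrey function, and they steer $u$ to zero by cutting $y$ off in time. The functions $g_i$ solve Cauchy problems in $x$, which ties the construction to one-dimensional or separable geometries \cite{MRRND,Meurer,Moyano}.

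A finite-dimensional linear system is flat if and only if it is controllable, and this is decided by the Hautus rank test. The first equivalence has been extended by algebraic methods to some networks of equations with constant coefficients \cite{WM}. To our knowledge, it was not known whether the heat equation in a general domain is flat. The second equivalence fails already in one space dimension: a system which passes the rank test may be null controllable only after a positive time, or never \cite{AKBGT,Dolecki}. The aim of this paper is to establish the correct parabolic form of both equivalences.

Let $H$ and $U$ be separable complex Hilbert spaces, with $\dim H=\infty$, and let $\A$ generate an analytic semigroup on $H$. Fix $\lambda_0$ in the resolvent set of $\A$, and let $H_{-1}$ be the completion of $H$ for the norm $\|(\lambda_0-\A)^{-1}\cdot\|$. We study the system
\be\label{sys}
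u_t=\A u+\B v,\qquad u(0)=u_0\in H,
\ee
where $\B\in\mathcal L(U,H_{-1})$. This includes boundary controls \cite{TW}. For $v\in L^2(0,T;U)$, the mild solution belongs to $C([0,T];H_{-1})$. The system is \emph{null controllable in time $T$} if for every $u_0$ some $v$ gives $u(T)=0$. The control of minimal norm is then a bounded linear function of $u_0$, and the norm $\cost(T)$ of this map is the \emph{cost}. We set
\[
P(\lambda):H\times U\to H_{-1},\qquad P(\lambda)(u,v)=(\lambda-\A)u-\B v .
\]

Some notation is needed to define flatness. For a compact interval $I$ and a Hilbert space $E$, $G^s(I,E)$ is the class of smooth functions with $\|y^{(i)}(t)\|\le C^{i+1}i!^s$ on $I$ for some $C$. For $0<\gamma<1$, $\OO_\gamma$ is the class of entire functions $F(\lambda)=\sum_iF_i\lambda^i$, with scalar, vector or operator values, such that
\[
\|F(\lambda)\|\le Ce^{C|\lambda|^\gamma}\ \text{ for some }C,\quad\text{or equivalently}\quad \|F_i\|\le \frac{C^{i+1}}{i!^{1/\gamma}}\ \text{ for some }C.
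\]
If $s<1/\gamma$, the inequality $(i+j)!\le2^{i+j}i!\,j!$ shows that $F(\partial_t)y:=\sum_iF_iy^{(i)}$ maps $G^s$ into $G^s$, and that $(FG)(\partial_t)=F(\partial_t)G(\partial_t)$. A \emph{trajectory} is a smooth function $w=(u,v)$ with $P(\partial_t)w=0$.

We call \eqref{sys} \emph{$\gamma$-parametrizable} if there are a Hilbert space $\Y$ and functions $\Psi:\C\to\mathcal L(\Y,H\times U)$ and $\Theta:\C\to\mathcal L(H\times U,\Y)$ in $\OO_\gamma$ such that, for all $I$ and all $s\in(1,1/\gamma)$,
\begin{enumerate}
\item[(a)] $\Psi(\partial_t)y$ is a trajectory for every $y\in G^s(I,\Y)$;
\item[(b)] every trajectory $w\in G^s(I,H\times U)$ equals $\Psi(\partial_t)y$ with $y=\Theta(\partial_t)w$.
\end{enumerate}
We call it \emph{$\gamma$-flat} if moreover $\Theta\Psi=I$. The Gevrey trajectories are then in one-to-one correspondence with arbitrary Gevrey functions $y$, through series of the form \eqref{series}. Our first result holds in any space dimension.

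\begin{theorem}\label{thm1}
Let $0<\gamma<1$. The following properties are equivalent.
\begin{enumerate}
\item[(i)] System \eqref{sys} is null controllable in every time, and $\cost(T)\le\exp(CT^{-\gamma/(1-\gamma)})$ for some $C$ and all $T\in(0,1]$.
\item[(ii)] There are $X,Y\in\OO_\gamma$ with $(\lambda-\A)X(\lambda)-\B Y(\lambda)=I$ on $H_{-1}$ for all $\lambda\in\C$.
\item[(iii)] System \eqref{sys} is $\gamma$-parametrizable.
\end{enumerate}
If $\dim U=m<\infty$, they hold if and only if \eqref{sys} is $\gamma$-flat with $\Y=\C^m$. If $U=U_1\oplus U_2$ with $\dim U_2=\infty$, and if {\rm(i)} holds with controls taking values in $U_1$, then \eqref{sys} is $\gamma$-flat.
\end{theorem}

The implication (iii)$\Rightarrow$(i) is the method of \cite{MRRND,MRR}, with a finer choice of the cut-off. The main point is the converse, which has three steps. First, the Laplace transform of the null controls in time $T$ yields a right inverse of $P(\lambda)$. It grows exponentially, but it has the size required in (ii) on the circle $|\lambda|=T^{-1/(1-\gamma)}$. Next, we glue the right inverses obtained for different $T$, without loss in the order of growth. Finally, we find a basis of $\ker P(\lambda)$ in $\OO_\gamma$. The link between controllability and Bezout identities such as (ii) is classical for delay systems \cite{Yamamoto}, and it underlies \cite{WM}.

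\begin{corollary}\label{cor1}
Let $\Omega\subset\R^d$, $d\ge2$, be a bounded connected open set with smooth boundary. The Dirichlet heat equation in $\Omega$, with a distributed control on a nonempty open set $\omega\subset\Omega$ or a Dirichlet control on a nonempty open set $\Gamma\subset\partial\Omega$, is $\frac12$-flat. Moreover, there are operators $G_i:L^2(\omega)\to L^2(\Omega)$ with $\|G_i\|\le C^{i+1}/(2i)!$ such that every uncontrolled solution satisfies
\be\label{recon}
u(t)=\sum_{i\ge0}G_i\big(\partial_t^iu(t)|_\omega\big),\qquad t>0 .
\ee
The same holds with $\partial_\nu u|_\Gamma$ in place of $u|_\omega$.
\end{corollary}

Here null controllability is an ingredient of the proof, and the flat output is in general not a local measurement. In one space dimension we can also decide when null controllability holds. Consider, for $u(x,t)\in\C^N$ and $Z=(u,au_x)$, the system
\begin{eqnarray}
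\rho(x)u_t&=&(a(x)u_x)_x+b(x)u_x+c(x)u+\rho(x)(Fv(t))(x),\quad x\in(0,1),\label{S1}\\
Dv(t)&=&\Gamma_0Z(0,t)+\Gamma_1Z(1,t).\label{S2}
\end{eqnarray}
The coefficients are complex $N\times N$ matrices, $\rho$ is Hermitian positive definite and $a$ is invertible a.e., and
\be\label{hyp}
a^{-1},\ ba^{-1},\ c,\ \rho\ \in L^1(0,1).
\ee
The state space $H$ has the norm $(\int_0^1u^*\rho u\,dx)^{1/2}$. The matrices $\Gamma_0,\Gamma_1$ are of size $2N\times2N$, and $F\in\mathcal L(U,H)$, $D\in\mathcal L(U,\C^{2N})$ are arbitrary. Our only other assumption is parabolicity: the operator $\A$ defined by \eqref{S1}--\eqref{S2} with $v=0$ generates an analytic semigroup. This holds for the equations of \cite[Theorem 1.1]{MRR}. It also holds for bounded measurable coefficients with $\re a\ge\varepsilon I$ and $\rho\ge\varepsilon I$, under Dirichlet, Robin or Kirchhoff conditions, so that finite networks are included.

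Let $\Phi(x,\lambda)$ solve
\[
\Phi_x=\begin{pmatrix}0&a^{-1}\\ \lambda\rho-c&-ba^{-1}\end{pmatrix}\Phi,\qquad\Phi(0,\lambda)=I .
\]
Its Taylor coefficients in $\lambda$ play the role of the $g_i$ in \eqref{series}. For $g\in H$, put
\[
M(\lambda)=\Gamma_0+\Gamma_1\Phi(1,\lambda),\qquad
J(\lambda)g=\Gamma_1\Phi(1,\lambda)\int_0^1\Phi(x,\lambda)^{-1}\binom{0}{\rho g}dx,
\]
\[
G(\lambda)=J(\lambda)F+D,\qquad Q(\lambda)=\big[\,M(\lambda),\,-G(\lambda)\,\big]:\C^{2N}\times U\to\C^{2N}.
\]
The smallest singular value $\delta(\lambda)=\min_{|\eta|=1}\|Q(\lambda)^*\eta\|$ measures the Hautus test at $\lambda$.

\begin{theorem}\label{thm2}
Let $\frac12\le\gamma<1$. System \eqref{S1}--\eqref{S2} has the properties {\rm(i)--(iii)} of Theorem \ref{thm1} if and only if $\delta(\lambda)\ge C^{-1}e^{-C|\lambda|^\gamma}$ for some $C>0$ and all $\lambda\in\C$.
\end{theorem}

Let $T_0\in[0,\infty]$ be the infimum of the times in which \eqref{S1}--\eqref{S2} is null controllable. Let $(\lambda_k)$ be the distinct zeros of $\Delta:=\det M$, which are the eigenvalues of $\A$. With $n=\lceil|\lambda_k|\rceil+1$ and $Q_j=Q^{(j)}(\lambda_k)/j!$, set
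\[
\mathcal T_k=\begin{pmatrix}Q_0&&&\\ Q_1&Q_0&&\\ \vdots&&\ddots&\\ Q_{n-1}&\cdots&Q_1&Q_0\end{pmatrix},\qquad
\sigma_k=\min_{|\eta|=1}\|\mathcal T_k^*\eta\| .
\]
Thus $\sigma_k^2$ is the smallest eigenvalue of a finite Hermitian matrix. Below, an upper limit over a bounded set is read as $0$.

\begin{theorem}\label{thm3}
If $\delta(\lambda_k)=0$ for some $k$, then $T_0=\infty$. Otherwise
\be\label{formula}
T_0=\limsup_{k\to\infty}\frac{\log(1/\sigma_k)}{|\re\lambda_k|},
\ee
and
\be\label{hautus}
T_H\le T_0\le(2N+1)T_H,\qquad\text{where}\quad
T_H:=\limsup_{\substack{|\lambda|\to\infty\\ \operatorname{dist}(\lambda,\{\lambda_k\})\le1}}\frac{\log(1/\delta(\lambda))}{|\re\lambda|}.
\ee
In particular, the system is null controllable in every time (resp.\ in some time) if and only if $\delta$ has no zero and $T_H=0$ (resp.\ $T_H<\infty$).
\end{theorem}

We make no claim about the time $T=T_0$. The derivatives in $\mathcal T_k$ are needed, since $T_H<T_0$ may occur (Remark \ref{example}).

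The closest earlier results are the following. Formulas for the minimal time were obtained by the moment method \cite{AKBGT} and, most generally, by the block moment method \cite{BBM,BM}. The latter assumes, among other things, that the eigenvalues can be gathered into separated groups of bounded size, which is not known under \eqref{hyp}. For recent work on cascade systems, see \cite{LPT}. An exponential Hautus condition is known to be necessary for null controllability \cite{DM}, and its sufficiency was studied in \cite{AKBGM} under structural hypotheses on the eigenvalues and eigenvectors. Theorem \ref{thm3} has no such hypotheses, and it allows any non-selfadjoint coupling and any number of controls.

If $N$ independent homogeneous conditions are imposed at $x=0$ and $N$ independent controls act in the remaining conditions, then $Q$ is block triangular and Theorem \ref{thm2} applies with $\gamma=1/2$. For $N=1$ and data in $H$, this gives the null controls of \cite{MRR} in every class $G^s$ with $1<s<2$, instead of $1<s<2-1/p$. The test can also be checked for strongly underactuated systems.

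\begin{corollary}\label{cor2}
Let $a,b,c,\rho$ be bounded measurable $N\times N$ matrices, with $\re a\ge\varepsilon I$ and $\rho=\rho^*\ge\varepsilon I$. For almost every $(\alpha,\beta)\in\C^{N\times N}\times\C^N$, equation \eqref{S1} with $F=0$ and
\[
u(0,t)=0,\qquad(au_x)(1,t)+\alpha u(1,t)=\beta v(t),\qquad v(t)\in\C,
\]
is $\frac12$-flat with a scalar flat output, and null controllable in every time $T\le1$ with cost at most $e^{C/T}$.
\end{corollary}

Section \ref{sec2} proves Theorem \ref{thm1} and Corollary \ref{cor1}. Section \ref{sec3} proves Theorems \ref{thm2} and \ref{thm3} and ends with an example. Corollary \ref{cor2} is proved in the appendix.

\section{Proof of Theorem \ref{thm1}}\label{sec2}

\subsection{Right inverses in $\OO_\gamma$}
We start with two classical facts.

\begin{lemma}\label{lemdiv}
Let $d\in\OO_\gamma$ be scalar and not identically zero.
\begin{enumerate}
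\item[(i)] The function $d$ has $O(R^\gamma)$ zeros in $|\lambda|\le R$, and the canonical product formed with any part of them belongs to $\OO_\gamma$.
\item[(ii)] If $f\in\OO_\gamma$ and $f/d$ is entire, then $f/d\in\OO_\gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from Jensen's formula and the standard bound for products of genus zero, as $\gamma<1$ \cite{Levin}. By Jensen's formula again, the mean of $\log|d|$ on $|\lambda|=R\ge1$ is bounded from below. Hence the means of $|\log|d||$ and of $\log^+\|f/d\|$ are $O(R^\gamma)$. The last function is subharmonic, so it is $O(R^\gamma)$ on $|\lambda|\le R/2$.
\end{proof}

The next result is a Mittag-Leffler procedure with bounds. It holds for operators between arbitrary Hilbert spaces.

\begin{proposition}\label{propglue}
Let $F\in\OO_\gamma$. Assume that, for every $R\ge1$, $F$ has a holomorphic right inverse on $|\lambda|<R$ of norm at most $Ce^{CR^\gamma}$, with $C$ independent of $R$. Then $F$ has a right inverse in $\OO_\gamma$.
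\end{proposition}
\begin{proof}
Let $L=4^{1/\gamma}$, $D_j=\{|\lambda|<L^j\}$ and $p_j=(L^j)^\gamma=4^j$. There are $c\ge1$ and right inverses $S_j$ on $D_j$ such that $\|F\|,\|S_j\|\le e^{cp_j}$ on $D_j$ for all $j\ge0$. We construct holomorphic right inverses $Z_j$ on $D_j$ with
\be\label{induc}
\|Z_j\|\le e^{10cp_j}\ \text{ on }D_j,\qquad\|Z_{j+1}-Z_j\|\le4e^{-p_j}\ \text{ on }D_{j-1}.
\ee
Take $Z_0=S_0$. Given $Z_j$, let $n$ be the least integer with $L^n\ge e^{19cp_j}$, and let $V$ be the sum of the first $n$ terms of the Taylor series of $Z_j$ at $0$. By Cauchy's estimates,
\[
\|V\|\le e^{10cp_j}\sum_{i<n}L^i\le2e^{29cp_j}\ \text{ on }D_{j+1},\qquad
\|Z_j-V\|\le e^{10cp_j}\sum_{i\ge n}L^{-i}\le2e^{-9cp_j}\ \text{ on }D_{j-1}.
\]
Put $Z_{j+1}=V+S_{j+1}(I-FV)$. Then $FZ_{j+1}=I$, and on $D_{j+1}$
\[
\|Z_{j+1}\|\le2e^{29cp_j}(1+e^{8cp_j})+e^{4cp_j}\le5e^{37cp_j}\le e^{10cp_{j+1}} .
\]
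On $D_{j-1}$ we have $Z_{j+1}-Z_j=(I-S_{j+1}F)(V-Z_j)$, whose norm is at most $4e^{-cp_j}$. This proves \eqref{induc}. Hence $Z_j$ converges locally uniformly to an entire right inverse, which is bounded by $e^{10cp_j}+C$ on $D_{j-1}$ and so belongs to $\OO_\gamma$.
\end{proof}

We shall use the matrix corona theorem in the form given in \cite{TreilWick}. \emph{Let $F$ be holomorphic on a disc, with values in $\mathcal L(E,\C^r)$ for a separable Hilbert space $E$, and let $\delta^2I\le FF^*\le I$ with $\delta>0$. Then $F$ has a holomorphic right inverse on this disc of norm at most}
\be\label{corona}
C_r\,\delta^{-(r+1)}\log(2/\delta).
\ee
Applying it on the discs $|\lambda|<R$, after dividing $F$ by a bound for its norm, and using Proposition \ref{propglue}, we obtain the following. For finite rows it goes back to \cite{Hormander}.

\begin{corollary}\label{corcorona}
If $F\in\OO_\gamma$ takes values in $\mathcal L(E,\C^r)$ and $\|F(\lambda)^*\eta\|\ge C^{-1}e^{-C|\lambda|^\gamma}|\eta|$ for all $\lambda$ and $\eta$, then $F$ has a right inverse in $\OO_\gamma$.
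\end{corollary}

\subsection{From null controllability to a parametrization}
It is enough to invert $P(\lambda)$ on $H$. Indeed, if $P(\lambda)S^0(\lambda)u_0=u_0$ for all $u_0\in H$, then
\be\label{extend}
S(\lambda)g:=(u_0,0)+(\lambda_0-\lambda)S^0(\lambda)u_0,\qquad u_0=(\lambda_0-\A)^{-1}g,
\ee
satisfies $P(\lambda)S(\lambda)g=g$ for all $g\in H_{-1}$.

\begin{lemma}\label{lemlaplace}
If \eqref{sys} is null controllable in time $T$, then $P$ has an entire right inverse $S_T$ with
\[
\|S_T(\lambda)\|\le C(1+\cost(T))(1+|\lambda|)^2e^{T\max(0,-\re\lambda)},
\]
where $C$ is uniform for bounded $T$.
\end{lemma}
\begin{proof}
Let $v$ be the null control of minimal norm for $u_0$, and let $u$ be the solution. Then $\|u(t)\|_{H_{-1}}\le C(1+\cost(T))\|u_0\|$. Let $\hat u(\lambda)=\int_0^Te^{-\lambda t}u(t)\,dt$, and define $\hat v$ in the same way. Since $u(T)=0$, we have $\hat u(\lambda)\in H$ and $(\lambda-\A)\hat u=u_0+\B\hat v$. The identity
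\[
\hat u=(\lambda_0-\A)^{-1}\big((\lambda_0-\lambda)\hat u+u_0+\B\hat v\big)
\]
shows that $\hat u$ is entire with values in $H$, and bounds its norm. It remains to take $S^0(\lambda)u_0=(\hat u(\lambda),\hat v(\lambda))$ in \eqref{extend}.
\end{proof}

Assume (i). For $R\ge1$, choose $T=R^{\gamma-1}$, so that $T^{-\gamma/(1-\gamma)}=TR=R^\gamma$. Then $\|S_T(\lambda)\|\le Ce^{CR^\gamma}$ for $|\lambda|<R$. Proposition \ref{propglue} gives a right inverse $S=(X,Y)\in\OO_\gamma$ of $P$, which is (ii).

Assume (ii), and set
\be\label{proj}
\Pi=I-SP\in\OO_\gamma .
\ee
Then $P\Pi=0$, and $\Pi(\partial_t)w=w$ for every Gevrey trajectory $w$. So (iii) holds with $\Y=H\times U$, $\Psi=\Pi$ and $\Theta=I$.

\subsection{From a parametrization to null controllability}
Assume (iii), and fix $s\in(1,1/\gamma)$. Let $T\le1$ and $n=\lceil T^{-\gamma/(1-\gamma)}\rceil$, so that $1/T\le n^{1/\gamma-1}$. The constants below do not depend on $T$. From $x^i/i!\le e^x$ we get, for fixed $\theta,C_1>0$,
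\be\label{sum}
\sum_{i\ge0}C_1^i\Big(\frac{n^i}{i!}\Big)^\theta\le e^{Cn}.
\ee
Let $\|u_0\|=1$ and $w_0(t)=(e^{t\A}u_0,0)$. By analyticity, $\|w_0^{(i)}\|\le C\,i!\,(C/T)^i$ on $I=[T/2,T]$. Using \eqref{sum} with $\theta=1/\gamma-1$, we see that $z=\Theta(\partial_t)w_0$ satisfies
\[
\|z^{(j)}\|\le\sum_{i\ge0}\frac{C^{i+1}(i+j)!}{i!^{1/\gamma}}\Big(\frac CT\Big)^{i+j}\le e^{Cn}\,j!\,\Big(\frac CT\Big)^j\quad\text{on }I.
\]

Put $m_j=n\max(1,(j/n)^s)/T$ for $j\ge1$, and $M_i=m_1\cdots m_i$, $M_0=1$. Since $s>1$, we have $\sum_j1/m_j\le CT$. Choose $c>0$, depending only on $s$, with $\sum_jc/m_j\le T/4$. Let $\chi$ be the convolution of the indicator function of $(-\infty,5T/8]$ with the uniform probability densities on all the intervals $[0,c/m_j]$. Then $\chi=1$ for $t\le5T/8$, $\chi=0$ for $t\ge7T/8$, and $|\chi^{(i)}|\le(2/c)^iM_i$.

The sequence $(m_j)$ is nondecreasing and $m_j\ge j/T$. Hence $M_jM_{i-j}\le M_i$ and $j!/T^j\le M_j$. By the Leibniz rule, $y=\chi z$ satisfies $\|y^{(i)}\|\le e^{Cn}C^iM_i$ on $I$. In particular $y\in G^s(I,\Y)$. As $n/T\le n^{1/\gamma}$,
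\[
\frac{M_i}{i!^{1/\gamma}}\le\prod_{j=1}^i\Big(\frac nj\Big)^{1/\gamma-s}\max\Big(\frac nj,1\Big)^s\le e^{sn}\Big(\frac{n^i}{i!}\Big)^{1/\gamma-s}.
\]
By \eqref{sum}, the trajectory $w=\Psi(\partial_t)y$ satisfies $\|w(t)\|\le e^{Cn}$ on $I$. It equals $w_0$ on $[T/2,5T/8)$, by property (b), and it vanishes on $(7T/8,T]$. Extended by $w_0$ on $[0,T/2]$, it steers $u_0$ to zero with a control of norm at most $e^{Cn}$. This proves (i).

\subsection{Construction of a flat output}
Suppose first that $\dim U=m<\infty$ and that (ii) holds. The operator $\Pi(\lambda)$ in \eqref{proj} is a projection onto $\ker P(\lambda)$. Its rank is constant by continuity, and equals $m$ at $\lambda_0$. We shall factor $\Pi$ by splitting off one generic section at a time, as in Serre's splitting theorem for projective modules. The next lemma makes general position quantitative.

\begin{lemma}\label{lemrandom}
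Let $f:\C\to[0,\infty)$ be a random function. Assume that there is a deterministic constant $A\ge1$ such that, for all integers $n\ge1$, $f$ is $e^{An^\gamma}$-Lipschitz on $|\lambda|\le n$, and
\[
\mathbb P(f(\lambda)\le\varepsilon)\le e^{An^\gamma}\varepsilon^4\qquad\text{for }|\lambda|\le n,\ \varepsilon>0 .
\]
Then almost surely there is $C$ with $f(\lambda)\ge C^{-1}e^{-C|\lambda|^\gamma}$ on $\C$.
\end{lemma}
\begin{proof}
For $\varepsilon\le1$, the disc $|\lambda|\le n$ has a net of mesh $\varepsilon e^{-An^\gamma}$ with at most $Cn^2\varepsilon^{-2}e^{2An^\gamma}$ points. If $f\le\varepsilon$ somewhere in the disc, then $f\le2\varepsilon$ at a point of the net. Hence
\[
\mathbb P\Big(\min_{|\lambda|\le n}f\le\varepsilon\Big)\le Cn^2e^{3An^\gamma}\varepsilon^2 .
\]
Letting $\varepsilon\to0$, we find that $f$ has no zero, almost surely. We conclude by taking $\varepsilon=e^{-2An^\gamma}$ and applying the Borel--Cantelli lemma.
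\end{proof}

\begin{proposition}\label{propfactor}
Let $E$ be a separable Hilbert space, and let $\Pi\in\OO_\gamma$ take values in the projections of $E$ of finite rank $m\ge1$. Then there are $\Psi:\C\to\mathcal L(\C^m,E)$ and $\Theta:\C\to\mathcal L(E,\C^m)$ in $\OO_\gamma$ with $\Psi\Theta=\Pi$ and $\Theta\Psi=I$.
\end{proposition}
\begin{proof}
It suffices to obtain $\Psi\Theta=\Pi$. Indeed, $\Psi$ is then injective and $\Theta$ surjective, so $\Pi^2=\Pi$ gives $\Theta\Psi=I$. We argue by induction on $m$.

Let $m=1$. Choose $g\in E$ with $\Pi g\not\equiv0$, and let $d$ be the canonical product over the zeros of the vector function $\Pi g$, counted with multiplicity. These are among the zeros of any nonzero component of $\Pi g$. By Lemma \ref{lemdiv}, $\psi=\Pi g/d$ belongs to $\OO_\gamma$. It has no zero, so it spans the range of $\Pi(\lambda)$ for every $\lambda$. Thus $\Pi=\psi\vartheta$ for an entire function $\vartheta$ with values in the dual of $E$. If $\langle\psi,e\rangle\not\equiv0$, then $\vartheta=\langle\Pi\,\cdot,e\rangle/\langle\psi,e\rangle$, and $\vartheta\in\OO_\gamma$ by Lemma \ref{lemdiv}.

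Let $m\ge2$. Choose $A\ge1$ with $\|\Pi\|+\|\Pi'\|\le e^{An^\gamma}$ on $|\lambda|\le n$ for all integers $n\ge1$. For each $n$, take a net in this disc of mesh $e^{-An^\gamma}/4$, with at most $Cn^2e^{2An^\gamma}$ points. At each point $\mu$ of the net, pick two orthonormal vectors $e_{n,\mu}^1,e_{n,\mu}^2$ in the range of $\Pi(\mu)$. Set
\[
g=\sum_{n,\mu}e^{-3An^\gamma}\big(\zeta^1_{n,\mu}e^1_{n,\mu}+\zeta^2_{n,\mu}e^2_{n,\mu}\big),
\]
where the $\zeta$'s are independent and uniformly distributed in the unit disc of $\C$. The series converges absolutely, with a deterministic bound.

Given $|\lambda|\le n$, some $\mu$ in the $n$th net satisfies $\|\Pi(\lambda)e^i_{n,\mu}-e^i_{n,\mu}\|\le1/4$ for $i=1,2$. Consequently
\[
\|\Pi(\lambda)(\zeta^1e^1_{n,\mu}+\zeta^2e^2_{n,\mu})\|\ge\tfrac12|(\zeta^1,\zeta^2)|\qquad\text{for }(\zeta^1,\zeta^2)\in\C^2.
\]
Fix all the other random variables. The pairs $(\zeta^1_{n,\mu},\zeta^2_{n,\mu})$ for which $\|\Pi(\lambda)g\|\le\varepsilon$ form a subset of $\C^2$ of diameter at most $4\varepsilon e^{3An^\gamma}$. So this event has probability at most $C\varepsilon^4e^{12An^\gamma}$. By Lemma \ref{lemrandom}, we can fix $g$ so that $\psi=\Pi g$ satisfies $\|\psi(\lambda)\|\ge C^{-1}e^{-C|\lambda|^\gamma}$.

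Corollary \ref{corcorona}, applied to $\lambda\mapsto\psi(\bar\lambda)^*$, yields $\vartheta\in\OO_\gamma$ with $\vartheta\psi=1$. Replacing $\vartheta$ by $\vartheta\Pi$, we may assume that $\vartheta\Pi=\vartheta$. Then $\Pi-\psi\vartheta$ is a projection of rank $m-1$, and the induction hypothesis applies to it.
\end{proof}

Apply Proposition \ref{propfactor} to \eqref{proj}. We get $P\Psi=P\Pi\Psi=0$, and $\Psi(\partial_t)\Theta(\partial_t)w=\Pi(\partial_t)w=w$ for every Gevrey trajectory. So \eqref{sys} is $\gamma$-flat with $\Y=\C^m$. Conversely, flatness implies (iii) by definition.

Suppose now that $U=U_1\oplus U_2$ as in the statement. We use the usual stabilization trick of module theory. Let $P_1$ be the restriction of $P$ to $\Y:=H\times U_1$. By (i)$\Rightarrow$(ii), it has a right inverse $S\in\OO_\gamma$. Let $\iota:U_2\to H_{-1}$ be unitary. For $w=(w_1,v_2)\in\Y\times U_2$ and $y\in\Y$, set
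\[
\Theta w=w_1+S(\iota-\B)v_2,\qquad
\Psi y=\big(y-S(\iota-\B)\iota^{-1}P_1y,\ \iota^{-1}P_1y\big).
\]
Since $Pw=P_1w_1-\B v_2$, we have $P\Psi=0$, $\Theta\Psi=I$ and $P_1\Theta w=Pw+\iota v_2$. The last identity shows that $\Psi(\partial_t)\Theta(\partial_t)w=w$ whenever $P(\partial_t)w=0$. This completes the proof of Theorem \ref{thm1}.\qed

\subsection{Proof of Corollary \ref{cor1}}
For the heat equation controlled from any nonempty open subset of $\Omega$, one has $\cost(T)\le e^{C/T}$ for $T\le1$ \cite{FCZ,FI}. The same bound for boundary controls follows by enlarging $\Omega$ near $\Gamma$. Let $U_1$ consist of the controls supported in a smaller open set, whose complement in $\omega$ (or $\Gamma$) has nonempty interior. The last assertion of Theorem \ref{thm1} then applies with $\gamma=1/2$.

Since $\A$ is selfadjoint, the dual of $H_{-1}$ is $D(\A)$. Taking adjoints in (ii), we get
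\[
X(\bar\lambda)^*(\lambda-\A)-Y(\bar\lambda)^*\B^*=I\quad\text{on }D(\A).
\]
An uncontrolled solution is analytic in $t>0$ with values in $D(\A)$. Replacing $\lambda$ by $\partial_t$ gives $u=-\sum_iY_i^*\B^*u^{(i)}$. This is \eqref{recon}, because $\B^*u$ is $u|_\omega$ or $-\partial_\nu u|_\Gamma$, and $(2i)!\le4^ii!^2$.\qed

\section{Proofs of Theorems \ref{thm2} and \ref{thm3}}\label{sec3}

\subsection{Reduction to the matrix $Q$}
Let $Lu=\rho^{-1}((au')'+bu'+cu)$, defined when $u,au'\in W^{1,1}(0,1)$ and $Lu\in H$. Write $\Gamma u=\Gamma_0Z(0)+\Gamma_1Z(1)$, so that $\A$ is the restriction of $L$ to $\{\Gamma u=0\}$.

Let $\kappa=(1+|\lambda|)^{1/2}$. In the variables $(\kappa u,au')$, the matrix of the equation for $\Phi$ has $L^1$ norm $O(\kappa)$, by \eqref{hyp}. Gronwall's lemma gives
\[
|\Phi(x,\lambda)|+|\Phi(x,\lambda)^{-1}|\le Ce^{C|\lambda|^{1/2}},\qquad0\le x\le1 .
\]
For $g\in H$ we have $\|\rho g\|_{L^1}\le C\|g\|$. The solutions of $(\lambda-L)u=g$ are given by
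\[
Z(x)=\Phi(x,\lambda)\xi-\Phi(x,\lambda)\int_0^x\Phi(x',\lambda)^{-1}\binom0{\rho g}dx',\qquad\xi=Z(0)\in\C^{2N}.
\]
We write the first $N$ components of this formula, and the boundary values, as
\be\label{general}
u=\varphi(\lambda)\xi+K(\lambda)g,\qquad\Gamma u=M(\lambda)\xi-J(\lambda)g .
\ee
The functions $\varphi,K,M,J,G,\Delta$ belong to $\OO_{1/2}$, and $\varphi(\lambda):\C^{2N}\to H$ is injective. The spectrum of $\A$ is the zero set of $\Delta$, and outside it
\be\label{resolvent}
(\lambda-\A)^{-1}=\varphi M^{-1}J+K .
\ee
Let $\mathcal D=\varphi(\lambda_0)M(\lambda_0)^{-1}$, so that $(\lambda_0-L)\mathcal D=0$ and $\Gamma\mathcal D=I$. System \eqref{S1}--\eqref{S2} is \eqref{sys} with $\B=F+(\lambda_0-\A)\mathcal DD$. For $g\in H$, the equation $P(\lambda)(u,v)=g$ means that $(\lambda-L)u=g+Fv$ and $\Gamma u=Dv$. By \eqref{general}, it is equivalent to
\be\label{equiv}
u=\varphi(\lambda)\xi+K(\lambda)(g+Fv),\qquad Q(\lambda)(\xi,v)=J(\lambda)g .
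\ee

\begin{lemma}\label{lemtransfer}
If one of $P$, $Q$ has a holomorphic right inverse $S$ on an open set, then so does the other, with norm at most $Ce^{C|\lambda|^{1/2}}(1+\|S(\lambda)\|)$. The same holds for right inverses at a single point.
\end{lemma}
\begin{proof}
If $QS=I$, take $(\xi,v)=SJg$ in \eqref{equiv} and use \eqref{extend}.

Conversely, let $PS=I$. Given $d\in\C^{2N}$, put $g=\mathcal Dd$ and $\xi_0=M(\lambda_0)^{-1}d$. Since $(\lambda-L)g=(\lambda-\lambda_0)g$ and $\Gamma g=d$, \eqref{general} gives
\[
d=M(\lambda)\xi_0-(\lambda-\lambda_0)J(\lambda)g .
\]
Let $(u,v)=S(\lambda)g$, and let $\xi$ be as in \eqref{equiv}. Then
\[
Q(\lambda)\big((\xi_0,0)-(\lambda-\lambda_0)(\xi,v)\big)=d .
\]
Formula \eqref{general} at $\lambda_0$ reads $\varphi(\lambda_0)\xi=u-K(\lambda_0)((\lambda_0-\lambda)u+g+Fv)$. As $\varphi(\lambda_0)$ has a bounded left inverse, $\xi$ is holomorphic and satisfies the required bound.
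\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By Lemma \ref{lemtransfer} and $\gamma\ge1/2$, property (ii) holds if and only if $Q$ has a right inverse in $\OO_\gamma$. A right inverse has norm at least $1/\delta(\lambda)$, so this implies the lower bound on $\delta$. The converse is Corollary \ref{corcorona}.
\end{proof}

\subsection{Null controls from local right inverses}
Adding a multiple of $\rho$ to $c$ translates the variable $\lambda$ and does not change $T_0$. We may therefore assume that the semigroup is exponentially stable, and that the closed discs of radius one centred at the $\lambda_k$ lie in a set
\[
\Sigma=\{\re z\le-1,\ |z|\le C_\Sigma|\re z|\}.
\]
After this translation, the number of block rows of $\mathcal T_k$ is $|\lambda_k|+O(1)$, which is all that we use.

The next proposition shows that null controllability is a local property in $\lambda$. Its proof is a form of the moment method \cite{FR}, with the eigenvalues grouped as in \cite{BBM}. Our groups may be arbitrarily large.

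\begin{proposition}\label{proplocal}
Let $\tau\ge0$ and $0<r\le1$. Assume that, for every $k$, $Q$ has a holomorphic right inverse on $|\lambda-\lambda_k|<r$ of norm at most $Ce^{\tau|\re\lambda_k|}$. Then \eqref{S1}--\eqref{S2} is null controllable in every time $T>\tau$.
\end{proposition}
\begin{proof}
\emph{Step 1: grouping the eigenvalues.} By Lemma \ref{lemdiv}, $\Delta$ has at most $C(1+R^{1/2})$ zeros in $|\lambda|\le R$, counted with multiplicity. Let $\Omega_j$ be the connected components of the union of the discs
\[
|z-\lambda_k|<\frac{\varepsilon_0}{1+|\lambda_k|}.
\]
The sum of the radii of those discs which meet a given disc of radius one is at most $C\varepsilon_0$. So, for $\varepsilon_0$ small, each $\Omega_j$ has diameter less than $r/2$, and $\partial\Omega_j$ is a finite union of arcs of bounded total length. We choose $\varepsilon_0$ so that no two circles are tangent.

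By Hadamard's theorem, $\Delta(z)=\Delta(0)\prod(1-z/\lambda_k)$, with repeated factors for multiple zeros. Let $z\in\partial\Omega_j$. There are $O(|z|^{1/2})$ factors with $|\lambda_k|\le2|z|$, each of modulus at least $c|z|^{-2}$. The product of the others has modulus at least $e^{-C|z|^{1/2}}$. Hence
\be\label{minmod}
|\Delta(z)|\ge\exp\big(-C|z|^{1/2}\log(2+|z|)\big),\qquad z\in\partial\Omega_j .
\ee

Let $u_0\in H$. Apply to $J(z)u_0$ the right inverse attached to one eigenvalue in $\Omega_j$. This gives functions $\xi_j,v_j$, holomorphic near $\overline{\Omega_j}$, such that
\be\label{localsol}
M\xi_j=Ju_0+Gv_j,\qquad\|v_j(z)\|\le Ce^{\tau|\re z|+C|z|^{1/2}}\quad\text{on }\overline{\Omega_j}.
\ee

\emph{Step 2: a multiplier.} Let $0<\varepsilon<T$, and let $a_i=c\,i^{-3/2}$ with $\sum_{i\ge1}a_i=\varepsilon$. Set
\[
W(z)=\prod_{i\ge1}\frac{1-e^{-a_iz}}{a_iz},\qquad\Lambda(z)=\Delta(z)W(z)e^{-(T-\varepsilon)z}.
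\]
The $i$th factor of $W$ is bounded by $e^{a_i\max(0,-\re z)}\min(1,2/(a_i|z|))$. Therefore
\[
|\Lambda(z)|\le Ce^{T\max(0,-\re z)}e^{-c_\varepsilon|z|^{2/3}}
\]
for some $c_\varepsilon>0$. By the Paley--Wiener theorem, $\Lambda$ is the Laplace transform of a smooth function $\ell$ supported in $[0,T]$.

On the cone generated by $\Sigma$, the function $(1-e^{-z})/z$ has no zero, tends to $1$ at the origin and tends to infinity at infinity. So its modulus is at least $e^{-C|z|}$ there, and $|W(z)|\ge e^{-C\varepsilon|z|}$ on $\Sigma$, with $C$ independent of $\varepsilon$. Since $T>\tau$, \eqref{minmod} and \eqref{localsol} allow us to fix $\varepsilon$ so small that, for some $c>0$,
\be\label{decay}
\frac{\|v_j(z)\|}{|\Lambda(z)|}\le Ce^{-c|z|},\qquad z\in\partial\Omega_j .
\ee

\emph{Step 3: the control.} For $t\ge0$, define
\[
\zeta(t)=\sum_j\frac1{2\pi i}\int_{\partial\Omega_j}e^{zt}\,\frac{v_j(z)}{\Lambda(z)}\,dz,\qquad
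v(t)=\int_0^t\ell(t')\zeta(t-t')\,dt'.
\]
By \eqref{decay}, the series converges uniformly, and $v$ is continuous. For $t\ge T$, Cauchy's theorem gives
\[
v(t)=\sum_j\frac1{2\pi i}\int_{\partial\Omega_j}e^{zt}v_j(z)\,dz=0 .
\]
So the Laplace transform $\hat v$ is entire. For $\re\lambda>0$ we have $\hat v=\Lambda\hat\zeta$, with
\[
\hat\zeta(\lambda)=\sum_j\frac1{2\pi i}\int_{\partial\Omega_j}\frac{v_j(z)}{\Lambda(z)}\frac{dz}{\lambda-z}.
\]
The $j$th term is the sum of the principal parts of $v_j/\Lambda$ at its poles in $\Omega_j$. By \eqref{decay}, $\hat\zeta$ extends to a meromorphic function on $\C$, and $\hat\zeta-v_j/\Lambda$ is holomorphic in $\Omega_j$. Thus $(\hat v-v_j)/\Delta$ is holomorphic in $\Omega_j$. Since $\Delta M^{-1}$ is entire, \eqref{localsol} shows that
\[
M^{-1}(Ju_0+G\hat v)=\xi_j+\Delta M^{-1}G\,\frac{\hat v-v_j}{\Delta}
\]
has no pole in $\Omega_j$. This function is therefore entire. By \eqref{equiv}, the Laplace transform $\hat u=(\lambda-\A)^{-1}(u_0+\B\hat v)$ of the solution on $(0,\infty)$ extends to an entire function.

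\emph{Step 4: the final state.} For $\re\lambda>0$,
\[
\hat u(\lambda)=\int_0^Te^{-\lambda t}u(t)\,dt+e^{-\lambda T}(\lambda-\A)^{-1}u(T).
\]
Hence, with $f=\A^{-1}u(T)\in H$, the function $(\lambda-\A)^{-1}f$ is entire. By \eqref{resolvent} and Lemma \ref{lemdiv}, it belongs to $\OO_{1/2}$. It is bounded for $\re\lambda\ge0$, and so also for $\re\lambda\le0$ by the Phragm\'en--Lindel\"of principle. It is thus constant, and it tends to $0$ as $\lambda\to+\infty$. We conclude that $f=0$, that is, $u(T)=0$.
\end{proof}

\subsection{End of the proof of Theorem \ref{thm3}}
Let $\tau_0$ be the right-hand side of \eqref{formula}. Both $\tau_0$ and $T_H$ are nonnegative, since $Q\in\OO_{1/2}$. The matrix $\mathcal T_k$ represents multiplication by $Q$ on power series in $\lambda-\lambda_k$, modulo $(\lambda-\lambda_k)^n$. If $S$ is a bounded holomorphic right inverse of $Q$ on $|\lambda-\lambda_k|<1$, then the matrix built from $S$ in the same way is a right inverse of $\mathcal T_k$. It is a compression of multiplication by $S$ on the Hardy space of the disc. Therefore
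\be\label{toeplitz}
1/\sigma_k\le\sup_{|\lambda-\lambda_k|<1}\|S(\lambda)\| .
\ee

Suppose that the system is null controllable in time $T$. By Lemmas \ref{lemlaplace} and \ref{lemtransfer}, $Q$ has an entire right inverse of norm at most $Ce^{T\max(0,-\re\lambda)+C|\lambda|^{1/2}}$. Hence $\delta$ has no zero, $T_H\le T$, and $\tau_0\le T$ by \eqref{toeplitz}. This proves the first assertion, together with $T_H\le T_0$ and $\tau_0\le T_0$.

Suppose next that $\delta(\lambda_k)>0$ for all $k$ and that $\tau_0<\infty$. Let $\tau>\tau_0$. Applying the right inverse of $\mathcal T_k$ of minimal norm to the block column $(I,0,\dots,0)$, we obtain a polynomial $S_k$ of degree less than $n$ such that
\[
QS_k=I+O\big((\lambda-\lambda_k)^n\big),\qquad\|S_k(\lambda)\|\le\frac{\sqrt n}{\sigma_k}\quad\text{for }|\lambda-\lambda_k|\le1 .
\]
For large $k$, the Schwarz lemma yields
\[
\|Q(\lambda)S_k(\lambda)-I\|\le Ce^{\tau|\lambda_k|}\,|\lambda-\lambda_k|^n\quad\text{for }|\lambda-\lambda_k|\le1.
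\]
Since $n=|\lambda_k|+O(1)$, this is at most $1/2$ on the disc of radius $r=e^{-\tau-1}$, for large $k$. On that disc, $S_k(QS_k)^{-1}$ is a right inverse of $Q$ of norm at most $Ce^{\tau|\re\lambda_k|}$. For each of the finitely many remaining $k$, the function $Q(\lambda_k)^*(Q(\lambda)Q(\lambda_k)^*)^{-1}$ is a right inverse near $\lambda_k$, and we decrease $r$ accordingly. Proposition \ref{proplocal} gives $T_0\le\tau$. This proves \eqref{formula}.

Finally, if $\delta(\lambda_k)>0$ for all $k$, then $\delta$ has no zero, because $M$ is invertible at all other points. Apply the corona bound \eqref{corona}, with $2N$ rows, on the disc $|\lambda-\lambda_k|<1$, after dividing $Q$ by a bound $Ce^{C|\lambda_k|^{1/2}}$ for its norm. Together with \eqref{toeplitz}, this gives $\tau_0\le(2N+1)T_H$, which completes the proof of \eqref{hautus}.\qed

\begin{remark}\label{example}\rm
Here is an elementary example with $T_H<T_0$. Let $\varepsilon_k=e^{-k^2\pi^2}$, and consider
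\[
u^1_t=u^1_{xx}+v(t)\sum_{k\ge1}\varepsilon_k^2\sin k\pi x,\qquad
u^2_t=u^2_{xx}+u^1+v(t)\sum_{k\ge1}\varepsilon_k\sin k\pi x,
\]
with homogeneous Dirichlet conditions. Let $z=\lambda+k^2\pi^2$, $|z|\le1$. Only the $k$th Fourier mode obstructs the inversion of $\lambda-\A$. After elimination of $u^1$, the operator $P(\lambda)$ reduces on this mode to the row
\[
\big(z^2,\ -\varepsilon_k(z+\varepsilon_k)\big).
\]
The minimum of its norm over the disc is of order $\varepsilon_k^2$, so $T_H=2$ by Lemma \ref{lemtransfer}. Every holomorphic right inverse $(X,Y)$ of the row has $Y'(0)=\varepsilon_k^{-3}$, and one is given by $X=\varepsilon_k^{-2}$, $Y=\varepsilon_k^{-3}z-\varepsilon_k^{-2}$. By Lemmas \ref{lemlaplace} and \ref{lemtransfer} and Proposition \ref{proplocal}, $T_0=3$.
\end{remark}

\section{Appendix: proof of Corollary \ref{cor2}}
Write the condition at $x=1$ as $EZ(1,t)=\beta'v(t)$, where $[E,\beta']$ is an $N\times(2N+1)$ matrix of independent standard complex Gaussian variables. Almost surely $E=[E_1,E_2]$ with $E_2$ invertible, and the condition is that of the corollary with $(\alpha,\beta)=E_2^{-1}(E_1,\beta')$. This pair has a positive density. It therefore suffices to prove the conclusion almost surely.

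Let $V(\lambda)$ consist of the last $N$ columns of $\Phi(1,\lambda)$, and let $f(\lambda)$ be the smallest singular value of the $N\times(N+1)$ matrix $[EV(\lambda),-\beta']$. Because of the condition $u(0,t)=0$, the matrix $Q$ is block triangular, with this matrix and the identity as diagonal blocks. So $1/\delta(\lambda)\le Ce^{C|\lambda|^{1/2}}(1+1/f(\lambda))$.

Factor $V(\lambda)=V_1V_2$, where $V_1$ has orthonormal columns. The bound on $\Phi^{-1}$ gives $|V_2^{-1}|\le Ce^{C|\lambda|^{1/2}}$. For fixed $\lambda$, the matrix $[EV_1,-\beta']$ is standard Gaussian. Its smallest singular value is at least $N^{-1/2}\min_id_i$, where $d_i$ is the distance from the $i$th row to the span of the others. This span has complex codimension at least two, so $\mathbb P(d_i\le\varepsilon)\le C\varepsilon^4$. Consequently
\[
\mathbb P(f(\lambda)\le\varepsilon)\le Ce^{C|\lambda|^{1/2}}\varepsilon^4 .
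\]
Conditionally on the event $|[E,\beta']|\le R$, where $R$ is any integer, $f$ satisfies the hypotheses of Lemma \ref{lemrandom} with $\gamma=1/2$. Hence, almost surely, $\delta(\lambda)\ge C^{-1}e^{-C|\lambda|^{1/2}}$ on $\C$. Theorems \ref{thm2} and \ref{thm1} give the result.\qed

\end{document}
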